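\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sign}{sign}

\title{$L^p$-distortion beyond the $p$-spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $s_p(X)$ be the best lower bound on the $L^p$-distortion $c_p(X)$ of an $n$-point metric space $X$ that the $p$-spectral gap of any weighted graph on $X$ can provide. We construct bounded degree graphs, and also abelian Cayley graphs, with $c_1(X)=\Theta(\log n)$ and $s_1(X)=O(1)$. Their distortion is as large as Bourgain's theorem allows, while spectral gaps certify only a constant. In the other direction, we prove that $c_p(X)=O(p\,s_p(X)(\log n)^{\max\{1/p,1/2\}})$ for every $X$. Our examples show that the power of $\log n$ is optimal for every $p\geq 1$. We also derive consequences for the compression of box spaces.
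\end{abstract}

\section{Introduction}

Let $(X,d)$ be a metric space with $n\geq 2$ points, and let $1\leq p<\infty$. The \textit{$L^p$-distortion} $c_p(X)$ is the infimum of the Lipschitz constants of the maps $F:X\to L^p$ satisfying $\|F(x)-F(y)\|\geq d(x,y)$ for all $x,y$. Bourgain \cite{Bou} proved that\footnote{Constants implied by $O,\Omega,\Theta$ may depend on $p$. Logarithms are in base 2, and balls are closed.} $c_p(X)=O(\log n)$, and expanders attain this bound \cite{LLR,Mat}. The argument for expanders extends to a general lower bound on $c_p$ in terms of the $p$-spectral gap: see Grigorchuk-Nowak \cite{GN}, Newman-Rabinovich \cite{NR} and Jolissaint-Valette \cite{JV}.

Jolissaint and Valette observe that their bound is not always of the right order. However, it uses only the gap of the given graph, and one can often do better by passing to a subgraph, changing the weights, or mapping another graph into $X$. We ask how much of the distortion can be detected when all of this is allowed. In particular, must a space which is extremal for Bourgain's theorem owe its distortion to a spectral gap?

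A \textit{weight} on $X$ is a symmetric function $w:X\times X\to[0,\infty)$ vanishing on the diagonal. Given a weight $w$, a probability measure $\pi$ which is not a point mass, and a map $F$ from $X$ to a normed space, set
$$
E_w(F)=\sum_{x,y}w(x,y)\|F(x)-F(y)\|^p,
$$
$$
V_\pi(F)=\sum_{x,y}\pi(x)\pi(y)\|F(x)-F(y)\|^p.
$$
We write $E_w(d)$ and $V_\pi(d)$ for the same sums with $d(x,y)$ in place of the norm. The \textit{$p$-spectral gap} $\lambda^{(p)}(w,\pi)$ is the infimum of $E_w(f)/V_\pi(f)$ over the real functions $f$ with $V_\pi(f)>0$. By integration,
\begin{equation}\label{poincare}
\lambda^{(p)}(w,\pi)\,V_\pi(F)\leq E_w(F)\qquad\mbox{for all }F:X\to L^p.
\end{equation}
Hence $c_p(X)$ is at least the \textit{spectral distortion}
$$
s_p(X):=\sup_{w\neq 0,\;\pi}\left(\lambda^{(p)}(w,\pi)\,\frac{V_\pi(d)}{E_w(d)}\right)^{1/p}.
$$
Taking $w$ and $\pi$ supported on two points shows that $s_p(X)\geq 1$. Graphs mapped into $X$ are accounted for, because pushing $w$ and $\pi$ forward cannot decrease the gap.

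Throughout the paper we put
$$
q=\min\{p,2\}.
$$
Our first result is a converse to the spectral bound.

\begin{Thm}\label{upper}
There is a universal constant $C$ such that, for every $n$-point metric space $X$ and every $1\leq p<\infty$,
$$
s_p(X)\leq c_p(X)\leq C\,p\;s_p(X)\,(\log n)^{1/q}.
$$
\end{Thm}

Our main result is that this loss does occur, even on graphs of the largest possible distortion.

\begin{Thm}\label{examples}
There is an infinite family of finite, connected graphs $X$ of maximal degree $4$ such that, for every $1\leq p<\infty$,
$$
c_p(X)=\Theta(\log|X|)\qquad\mbox{and}\qquad s_p(X)=\Theta\big((\log|X|)^{1-1/q}\big).
$$
In particular $c_1(X)=\Theta(\log|X|)$ and $s_1(X)=O(1)$. The same estimates hold for a family of Cayley graphs of elementary abelian $2$-groups, of degree $\Theta(\log|X|)$.
\end{Thm}

\begin{Cor}\label{ratio}
Among metric spaces with at most $n$ points, the supremum of $c_p(X)/s_p(X)$ is $\Theta((\log n)^{\max\{1/p,1/2\}})$.
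\end{Cor}

For instance, Euclidean distortion of order $\log n$ always comes with a spectral lower bound of order $\sqrt{\log n}$, and no better one can be guaranteed. Replacing $d$ by its powers in our examples, we will see that Theorem \ref{upper} is also sharp when $s_p(X)$ is bounded, or is any power of $\log n$ up to $(\log n)^{1-1/q}$.

\medskip
Theorem \ref{upper} is proved in section 2. Section 3 gives a criterion for a graph to have large $c_p$ and small $s_p$. We apply it in section 4 to obtain Theorem \ref{examples} and Corollary \ref{ratio}. Earlier work, and the ideas borrowed from it, are discussed in section 5. Section 6 deals with box spaces.

\section{Proof of Theorem \ref{upper}}

We write $s=s_p(X)$. Since $\ell^q$ embeds isometrically into $L^p$, it is enough to embed $X$ into $\ell^q$. The embedding will come from finer and finer partitions of unity, the energy spent on each refinement being bounded by a decrease of entropy. We need three lemmas. The first is the usual duality argument.

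\begin{Lem}\label{duality}
Let $\mathcal{K}$ be a convex set of weights on $X$, and let $B>0$. Suppose that, for every weight $w$ which is positive off the diagonal, some $K\in\mathcal{K}$ satisfies $\sum wK\leq B\sum wd^q$. Then some $K\in\mathcal{K}$ satisfies $K\leq 2Bd^q$.
\end{Lem}

{\bf Proof:} If not, separate $\mathcal{K}$ from the open convex set of symmetric kernels which are smaller than $2Bd^q$ off the diagonal. This gives a weight $w\neq0$ with $\sum wK\geq 2B\sum wd^q$ for all $K\in\mathcal{K}$. A small positive perturbation of $w$ contradicts the assumption.
\hfill$\square$

\medskip
For $a,b\geq 0$, set $J(a,b)=|a-b|^q/(a+b)^{q-1}$, with $J(0,0)=0$.

\begin{Lem}\label{chain}
Let $a,b\geq 0$.
\begin{enumerate}
\item $\frac12|a^{1/q}-b^{1/q}|^q\leq J(a,b)\leq 4|a^{1/q}-b^{1/q}|^q$.
\item If $(\theta_1,\theta_2)$ and $(\theta_1',\theta_2')$ are probability vectors, then
$$
\sum_{j}J(a\theta_j,b\theta_j')\leq J(a,b)+8\min\{a,b\}\sum_jJ(\theta_j,\theta_j').
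$$
\end{enumerate}
\end{Lem}

{\bf Proof:} 1) Assume $a\geq b$. Then $a-b$ lies between $a^{1-1/q}(a^{1/q}-b^{1/q})$ and $q$ times this quantity, and $a\leq a+b\leq 2a$. Both bounds follow.

2) There is equality if $ab=0$, so assume $ab>0$. Put $c_j=a\theta_j+b\theta_j'$, discard any index with $c_j=0$, and let
$$
t=\frac{a-b}{a+b},\qquad t_j=\frac{a\theta_j-b\theta_j'}{c_j}.
$$
Then $\sum c_j=a+b$ and $\sum c_j(t_j-t)=0$. The function $\eta(t)=|t|^{q-1}\sign(t)$ satisfies $|\eta(t)-\eta(t')|\leq2|t-t'|^{q-1}$. Integrating, we get
$$
|t_j|^q\leq|t|^q+q\,\eta(t)(t_j-t)+2|t_j-t|^q.
$$
Multiply by $c_j$ and sum. The linear terms cancel, leaving
$$
\sum_jJ(a\theta_j,b\theta_j')\leq J(a,b)+2\sum_jc_j|t_j-t|^q.
$$
Finally,
$$
t_j-t=\frac{2ab(\theta_j-\theta_j')}{(a+b)c_j},\quad \frac{ab}{a+b}\leq\min\{a,b\},\quad c_j\geq\min\{a,b\}(\theta_j+\theta_j'),
$$
so that $c_j|t_j-t|^q\leq 4\min\{a,b\}J(\theta_j,\theta_j')$.
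\hfill$\square$

\medskip
The definition of $s$ enters through the next lemma. We write $\pi(f)$ for $\sum_x\pi(x)f(x)$.

\begin{Lem}\label{dirichlet}
Let $r>0$, and let $\pi$ be a probability measure giving mass at most $\frac12$ to every ball of radius $r$. Let $v$ be a weight with $\sum_yv(x,y)d(x,y)^q\leq\pi(x)$ for all $x$. Then there is $g:X\to[0,\infty)$ such that $\pi(\supp g)\leq\frac12$, $\pi(g^q)>0$ and
$$
\sum_{x,y}v(x,y)|g(x)-g(y)|^q\leq\Big(\frac{6ps}{r}\Big)^q\pi(g^q).
$$
\end{Lem}

{\bf Proof:} Let $v'=vd^{q-p}$ off the diagonal. Since $E_{v'}(d)\leq1$ and $V_\pi(d)\geq r^p/2$, we have $\lambda^{(p)}(v',\pi)\leq2(s/r)^p$. Choose $f$ with $V_\pi(f)>0$ and $E_{v'}(f)\leq3(s/r)^pV_\pi(f)$, and subtract a median of $f$ for $\pi$. We have
$$
V_\pi(f)\leq2^p\big(\pi(f_+^p)+\pi(f_-^p)\big),\qquad E_{v'}(f_+)+E_{v'}(f_-)\leq E_{v'}(f).
$$
So one of $f_+,f_-$, call it $h$, satisfies $\pi(h^p)>0$ and $E_{v'}(h)\leq(6s/r)^p\pi(h^p)$. Also $\pi(\supp h)\leq\frac12$. For $p\leq2$, take $g=h$.

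For $p>2$, take $g=h^{p/2}$. With $M(x,y)=\max\{h(x),h(y)\}$, we have $|g(x)-g(y)|\leq\frac p2M^{p/2-1}|h(x)-h(y)|$. H\"older's inequality for the measure $vd^2$ gives
$$
\sum v\,|g(x)-g(y)|^2\leq\frac{p^2}{4}\Big(\sum vd^2M^p\Big)^{1-2/p}E_{v'}(h)^{2/p}.
$$
The assumption on $v$ gives $\sum vd^2M^p\leq2\pi(h^p)$, and the result follows.
\hfill$\square$

\medskip
Now fix a weight $w$, positive off the diagonal, with $\sum wd^q=1$. Then $\mu(x)=\sum_yw(x,y)d(x,y)^q$ is a probability measure of full support. For a non-zero function $u:X\to[0,\infty)$, let $\pi_u=u\mu/\mu(u)$, and define
\begin{align*}
H(u)&=-\mu(u)\sum_x\pi_u(x)\log\pi_u(x),\\
\cE_r(u)&=\sum_{d(x,y)\leq r}w(x,y)J(u(x),u(y)),\\
T_r(u)&=\sum_{x:\;\pi_u(B(x,r))\leq1/2}\mu(x)u(x).
\end{align*}
All three are set to $0$ for $u=0$. A \textit{decomposition} of $u$ is a finite family $U$ of non-negative functions with sum $u$; zero members are discarded. Its \textit{mesh} is the largest diameter of the support of a member. We extend $H$, $\cE_r$ and $T_r$ to families by summation. By Jensen's inequality,
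\begin{equation}\label{entropy}
\begin{split}
H(u)-H(U)&=\sum_{u'\in U}\mu(u')\sum_x\pi_{u'}(x)\log\frac{\pi_{u'}(x)}{\pi_u(x)}\\
&\geq\sum_{u'\in U}\mu(u')\log\frac{1}{\pi_u(\supp u')}.
\end{split}
\end{equation}
If $U$ has mesh at most $r$, then $\supp u'\subset B(x,r)$ whenever $u'(x)>0$. In that case (\ref{entropy}) gives
\begin{equation}\label{tail}
H(u)-H(U)\geq\sum_x\mu(x)u(x)\log\frac1{\pi_u(B(x,r))}\geq T_r(u).
\end{equation}
For $\theta:X\to[0,1]$, let $\Gamma_\theta(x,y)=J(\theta(x),\theta(y))+J(1-\theta(x),1-\theta(y))$. By Lemma \ref{chain}, splitting $u$ into $\theta u$ and $(1-\theta)u$ increases $\cE_r$ by at most
\begin{equation}\label{cost}
8\sum_{d(x,y)\leq r}w(x,y)\min\{u(x),u(y)\}\,\Gamma_\theta(x,y).
\end{equation}

\begin{Prop}\label{onescale}
Let $A=200(6ps)^q$ and $r>0$. Every $u:X\to[0,\infty)$ has a decomposition $U$ of mesh at most $8r$ such that
$$
\cE_r(U)\leq\cE_r(u)+Ar^{-q}\big(H(u)-H(U)+T_r(U)\big).
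$$
\end{Prop}

{\bf Proof:} Put $\tau=Ar^{-q}$ and $P=\cE_r+\tau H$. We must achieve $P(U)\leq P(u)+\tau T_r(U)$. Call $u\neq0$ \textit{concentrated} if $\pi_u(B(o,r))>\frac12$ for some $o\in X$.

\smallskip
\textit{Step 1: every $u\neq0$ has a decomposition $U$ into concentrated functions with $P(U)\leq P(u)$.}

The function $P$ is continuous and positively homogeneous, and the convex hull of the compact set $\{(u',P(u')):u'\geq0,\ \mu(u')=1\}$ is compact. Hence some decomposition of $u$ minimizes $P$. It is therefore enough to show that a non-concentrated $u\neq0$ can be split so as to decrease $P$ strictly.

Apply Lemma \ref{dirichlet} to $\pi_u$ and to the weight
$$
v(x,y)=w(x,y)\min\{u(x),u(y)\}/\mu(u).
$$
Rescale the resulting function $g$ so that $\theta:=g^q\leq\frac12$. The second term of $\Gamma_\theta$ is then at most the first, so $\Gamma_\theta(x,y)\leq8|g(x)-g(y)|^q$. By (\ref{cost}), splitting $u$ along $\theta$ increases $\cE_r$ by at most $64(6ps/r)^q\mu(\theta u)$. By (\ref{entropy}), it decreases $H$ by at least $\mu(\theta u)>0$. So $P$ decreases strictly.

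\smallskip
\textit{Step 2: a concentrated $u$ can be written as $u_1+u_2$, with $u_1,u_2\geq0$, $\diam(\supp u_1)\leq8r$, $\supp u_2\subsetneq\supp u$ and}
$$
P(u_1)+P(u_2)\leq P(u)+\tau T_r(u_1).
$$

Choose $o$ with $\pi_u(B(o,r))>\frac12$. Let $t:X\to[0,1]$ be $\frac1r$-Lipschitz, equal to $1$ on $B(o,3r)$ and to $0$ outside $B(o,4r)$. Set
$$
\theta=\frac{t^q}{t^q+(1-t)^q},\qquad u_1=\theta u,\qquad u_2=(1-\theta)u.
$$
The conditions on the supports hold. The vector $(\theta^{1/q},(1-\theta)^{1/q})$ is the normalization in $\ell^q$ of $(t,1-t)$, and normalization is $4$-Lipschitz on vectors of norm at least $\frac12$. So Lemma \ref{chain} gives $\Gamma_\theta(x,y)\leq128(d(x,y)/r)^q$. Moreover, $\Gamma_\theta(x,y)=0$ if $x\in B(o,2r)$ and $d(x,y)\leq r$. As $A\geq1024$, the increase (\ref{cost}) is at most
$$
\tau\sum_{x\notin B(o,2r)}\mu(x)u(x)\leq\tau\big(T_r(u_1)+\mu(u_2)\big).
$$
Here we used that $\pi_{u_1}(B(o,r))>\frac12$, and that $B(x,r)$ misses $B(o,r)$ when $x\notin B(o,2r)$. The support of $u_2$ also misses $B(o,r)$, so (\ref{entropy}) gives $\mu(u_2)\leq H(u)-H(u_1)-H(u_2)$. This completes Step 2.

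\smallskip
The proposition follows by induction on $|\supp u|$, the case $u=0$ being trivial. Apply Step 1 to $u$, then Step 2 to each piece, and then the induction hypothesis to each of the functions $u_2$.
\hfill$\square$

\medskip
{\bf Proof of Theorem \ref{upper}:} Let $r_k=8^{-k}\diam(X)$, and let $U_0$ consist of the constant function $1$. For $k\geq1$, obtain $U_k$ by applying Proposition \ref{onescale} with $r=r_k$ to each member of $U_{k-1}$. Write $H_k=H(U_k)$ and $e_k=\cE_{r_k}(U_k)$. Then $e_0=0$ and $\log n\geq H_0\geq H_1\geq\dots\geq0$.

Since $U_{k+1}$ has mesh at most $r_k$, (\ref{tail}) gives $T_{r_k}(U_k)\leq H_k-H_{k+1}$. Since also $\cE_{r_k}\leq\cE_{r_{k-1}}$, we obtain
\begin{equation}\label{recursion}
e_k\leq e_{k-1}+Ar_k^{-q}(H_{k-1}-H_{k+1}).
\end{equation}
Multiply by $r_k^q$ and sum, using $r_k^q\leq r_{k-1}^q/8$. The entropies telescope, so
$$
\sum_kr_k^qe_k\leq3A\log n.
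$$

Consider the non-negative unit vectors $\Phi_k(x)=(u(x)^{1/q})_{u\in U_k}$ of $\ell^q$. They satisfy $\|\Phi_k(x)-\Phi_k(y)\|^q\leq2$, with equality if $d(x,y)>8r_k$. By Lemma \ref{chain},
\begin{equation}\label{Phi}
\sum_{x,y}w(x,y)\|\Phi_k(x)-\Phi_k(y)\|^q\leq2e_k+2\sum_{d(x,y)>r_k}w(x,y).
\end{equation}
Let $F=\bigoplus_{k\geq1}64r_k\Phi_k$. For $x\neq y$, some $k$ satisfies $8r_k<d(x,y)\leq64r_k$, so $F$ does not decrease distances. From (\ref{Phi}) and $\sum wd^q=1$ we get
$$
\sum_{x,y}w(x,y)\|F(x)-F(y)\|^q\leq64^q(6A\log n+3).
$$
The kernels $\|F(x)-F(y)\|^q$, for maps $F:X\to\ell^q$ which do not decrease distances, form a convex set (take direct sums). As $w$ was arbitrary, Lemma \ref{duality} gives $c_p(X)^q\leq2\cdot64^q(6A\log n+3)$, which is the required bound.
\hfill$\square$

\section{Estimates on $s_p$ and $c_p$}

To bound $s_p$ from above, it suffices to have a map which is bi-Lipschitz up to a fixed fraction of the diameter. Such a map may identify distant points.

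\begin{Lem}\label{local}
Let $L\geq1$ and $0<r\leq\diam(X)$. Suppose that $\phi:X\to L^p$ is $1$-Lipschitz, and that $\|\phi(x)-\phi(y)\|\geq d(x,y)/L$ whenever $d(x,y)\leq r$. Then
$$
s_p(X)\leq32L\,\diam(X)/r.
$$
\end{Lem}

{\bf Proof:} By (\ref{poincare}), it is enough to find, for each $\pi$, a $1$-Lipschitz map $F:X\to L^p$ with
$$
V_\pi(d)\leq(32L\diam(X)/r)^p\,V_\pi(F).
$$
Put $\delta=r/(4L)$. If $V_\pi(\phi)\geq\delta^p/4$, take $F=\phi$. Otherwise, by Markov's inequality, there is a point $o$ such that $B=\{x:\|\phi(x)-\phi(o)\|\leq\delta\}$ has mass at least $\frac34$. Two points of $B$ at distance at most $r$ are in fact at distance at most $2L\delta=r/2$. So $d(x,y)\leq r$ is an equivalence relation on $B$, whose classes have diameter at most $r/2$.

Suppose that every class has mass at most $\frac14$. Then some union $S$ of classes has mass in $[\frac14,\frac12]$, and $\pi(B\setminus S)\geq\frac14$. The function $F=d(\cdot,S)$ has $V_\pi(F)\geq r^p/8$, which is enough.

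Suppose finally that some class $S$ has mass greater than $\frac14$, and take $F=\frac12(\phi\oplus d(\cdot,S))$. For $x\in X$ and $y\in S$ we have $d(x,y)\leq4L\|F(x)-F(y)\|$: use the first summand if $d(x,y)\leq r$, and the second otherwise. By the triangle inequality, $V_\pi(d)\leq2^p\sum_x\pi(x)d(x,y)^p$ for every $y$. Averaging over $y\in S$ gives $V_\pi(d)\leq4(8L)^pV_\pi(F)$.
\hfill$\square$

\medskip
To bound $c_p$ from below we use, as in \cite{JV}, the displacement of a permutation. Here the permutation is an involution, and a gap is required only for odd functions. On a regular graph, $\E|h|^p$ denotes the mean over vertices, and $\E|\nabla h|^p$ the mean of $|h(x)-h(y)|^p$ over edges.

\begin{Lem}\label{odd}
Let $\iota$ be an involutive automorphism of a finite regular graph $Z$. Suppose that, for some $\kappa>0$,
\begin{equation}\label{oddgap}
\kappa\,\E|h|^2\leq\E|\nabla h|^2\qquad\mbox{whenever }h\circ\iota=-h.
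\end{equation}
Then every $F:Z\to L^p$ satisfies $\E\|F-F\circ\iota\|^p\leq(8p/\kappa)^p\,\E\|\nabla F\|^p$.
\end{Lem}

{\bf Proof:} Let $h$ be odd. For $t>0$, the function $h_t=1_{\{h>t\}}-1_{\{h<-t\}}$ is odd, with $|h_t|^2=|h_t|$ and $|\nabla h_t|^2\leq2|\nabla h_t|$. Apply (\ref{oddgap}) to $h_t$ and integrate in $t$, to get $\kappa\,\E|h|\leq2\,\E|\nabla h|$. Now use this for $|h|^p\sign(h)$. By H\"older's inequality and regularity,
$$
\kappa\,\E|h|^p\leq2p\,(2\,\E|h|^p)^{1-1/p}(\E|\nabla h|^p)^{1/p}.
$$
Hence $\E|h|^p\leq(4p/\kappa)^p\,\E|\nabla h|^p$. Taking $h=f-f\circ\iota$ proves the lemma for real functions $f$, and integration gives the general case.
\hfill$\square$

\medskip
Below, $|y|$ is the number of non-zero coordinates of a vector $y$.

\begin{Prop}\label{criterion}
Consider a family of finite, connected graphs $X$, indexed by a parameter $m\to\infty$. Assume the following, with $\varepsilon,\kappa>0$ independent of $m$.
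\begin{enumerate}
\item[(i)] $\log|X|=\Theta(m)$ and $\diam(X)=O(m)$.
\item[(ii)] There is an $O(1)$-Lipschitz map $\phi$ from $X$ to a Hamming cube, with $|\phi(x)-\phi(y)|\geq d(x,y)/2$ whenever $d(x,y)\leq\varepsilon m$.
\item[(iii)] Some regular subgraph $Z$ of $X$ has an involutive automorphism $\iota$ without fixed vertices, such that (\ref{oddgap}) holds and $\phi\circ\iota=\phi$ on $Z$.
\end{enumerate}
Then, for $1\leq p<\infty$ and $1/q\leq\beta\leq1$,
$$
c_p(X,d^\beta)=\Theta(m^\beta)\qquad\mbox{and}\qquad s_p(X,d^\beta)=\Theta(m^{\beta-1/q}).
$$
\end{Prop}

{\bf Proof:} By (ii) and (iii), $d(x,\iota x)>\varepsilon m$ for every vertex $x$ of $Z$. So Lemma \ref{odd} gives $c_p(X,d^\beta)\geq\kappa(\varepsilon m)^\beta/(8p)$.

View the cube inside $\ell^q\subset L^p$, so that $\|\phi(x)-\phi(y)\|=|\phi(x)-\phi(y)|^{1/q}$. Since $d^{1/q}\leq d^\beta$, a constant multiple of $\phi$ satisfies the assumptions of Lemma \ref{local} for the metric $d^\beta$, with $r=(\varepsilon m)^\beta$ and $L=O(m^{\beta-1/q})$. Thus $s_p(X,d^\beta)=O(m^{\beta-1/q})$. The two remaining inequalities follow from these and Theorem \ref{upper}.
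\hfill$\square$

\section{Applications}

We check the assumptions of Proposition \ref{criterion} for two families. With $\beta=1$, this proves Theorem \ref{examples}. The other values of $\beta$ give the sharpness statement made after Corollary \ref{ratio}.

\subsection{Abelian Cayley graphs}

Let $m$ be large and even, and let $\varepsilon=2^{-12}$. There is an $\frac m2\times m$ matrix $M$ over $\F_2$, with at most $8$ non-zero entries in each column, such that
\begin{equation}\label{ldpc}
|Mx|\geq|x|\qquad\mbox{whenever }|x|\leq\varepsilon m.
\end{equation}
This is the standard construction of an expander code \cite{SS}, which we recall. Let each column be the sum of $8$ independent, uniformly chosen basis vectors. The probability that some $j$ columns involve fewer than $5j$ distinct basis vectors is at most $\binom mj2^{8j}(16j/m)^{3j}$, which is at most $4^{-j}$ for $j\leq\varepsilon m$. So, for some choice, this happens for no such $j$. Among the $8j$ basis vectors chosen for any $j\leq\varepsilon m$ columns, at least $2j$ then occur exactly once, and (\ref{ldpc}) follows.

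At most $2^{m/2}\cdot2^{0.47m}<2^m$ vectors of $\F_2^m$ lie within distance $m/10$ of the row space of $M$. Choose $\omega\in\F_2^m$ outside this set. Let
$$
G=\{(Mx,\omega\cdot x):x\in\F_2^m\}\subset\F_2^{m/2}\times\F_2,
$$
and let $X$ be the Cayley graph of $G$ with respect to the images $g_1,\dots,g_m$ of the basis vectors. These are distinct and non-zero by (\ref{ldpc}).

We have $|G|\leq2^m$ and $\diam(X)\leq m$. By (\ref{ldpc}), the vectors $x$ with $|x|\leq\varepsilon m/2$ have distinct images in $G$, so (i) holds. The projection $\phi$ onto $\F_2^{m/2}$ is $8$-Lipschitz. An element of word length $j$ is the image of a vector $x$ with $|x|=j$, so (\ref{ldpc}) also gives (ii).

As $\omega$ is not in the row space of $M$, it is not orthogonal to $\ker M$. Hence $z=(0,1)$ belongs to $G$. Take $Z=X$, and let $\iota$ be the translation by $z$, which preserves $\phi$. The odd functions are spanned by the characters $\chi(y,b)=(-1)^{\xi\cdot y+b}$, with $\xi\in\F_2^{m/2}$. For each of them, the number of $i$ with $\chi(g_i)=-1$ is $|M^T\xi+\omega|>m/10$. So (\ref{oddgap}) holds with $\kappa=2/5$, which proves (iii).
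\hfill$\square$

\medskip
Since this construction works for all large even $m$, it gives the lower bound in Corollary \ref{ratio}. The upper bound is Theorem \ref{upper}.

\subsection{Graphs of bounded degree}

We start from connected $3$-regular graphs $Y=(V,E)$ on $N\to\infty$ vertices, with girth $\Omega(\log N)$ and with first non-zero Laplace eigenvalue $\lambda=\Omega(1)$. Such graphs are constructed in \cite{Mor}, Theorem 5.13; their diameter is $O(\log N)$. Let $m=\lfloor\log N\rfloor-1$ and $G=\F_2^m\times\F_2$, so that $|G|\leq N$. Fix $0<\varepsilon\leq2^{-24}$ such that $\varepsilon m$ is always smaller than the girth. A path is understood to have no repeated vertex.

\begin{Lem}\label{labels}
For large $N$, there are maps $\ell:E\to\{1,\dots,m\}$ and $\sigma:E\to\F_2$ with the following properties.
\begin{enumerate}
\item On every path with $j\leq\varepsilon m$ edges, at least $j/2$ values of $\ell$ occur exactly once.
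\item For all $\xi\in\F_2^m$ and $b:V\to\F_2$, more than $|E|/50$ edges $uv$ satisfy $\sigma(uv)+\xi_{\ell(uv)}\neq b(u)+b(v)$.
\end{enumerate}
\end{Lem}

{\bf Proof:} 1) Choose the labels independently and uniformly. If a path with $j\leq\varepsilon m$ edges violates the condition, then at least $j/4$ of its edges repeat an earlier label. This has probability at most $2^j\varepsilon^{j/4}\leq32^{-j}$.

Give a path $P$ with $j$ edges the parameter $x_P=16^{-j}$. An edge lies on at most $i2^{i-1}$ paths with $i$ edges, and $\sum_ii2^{i-1}16^{-i}<\frac12$. Therefore
$$
x_P\prod_{P'}(1-x_{P'})\geq16^{-j}\,2^{-j}=32^{-j},
$$
where the product is over the paths sharing an edge with $P$. This is the hypothesis of the Lov\'asz local lemma (\cite{AS}, Lemma 5.1.1), so some labelling has no violation.

2) Once $\ell$ is fixed, there are $2^{m+N}$ pairs $(\xi,b)$, and each excludes at most $2^{0.15|E|}$ maps $\sigma$. Since $|E|=3N/2$, fewer than $2^{|E|}$ maps are excluded in all.
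\hfill$\square$

\medskip
Let $Z$ be the covering of $Y$ with vertex set $V\times G$ in which, for $uv\in E$,
$$
(u,a)\sim\big(v,\;a+(e_{\ell(uv)},\sigma(uv))\big),
$$
where $e_1,\dots,e_m$ is the standard basis of $\F_2^m$. This graph is $3$-regular, but we have not controlled its connectivity or diameter. To do so, choose distinct vertices $v_c\in V$ for $c\in G\setminus\{0\}$. For each $c$ and each unordered pair $\{a,a+c\}$, join $(v_c,a)$ to $(v_c,a+c)$ by a new path with $2m$ edges, called a \textit{handle}. The resulting graph $X$ has maximal degree $4$.

\medskip
\textit{Condition (i).} We have $N\leq|X|\leq(m+1)N^2$. To go from $(u,a)$ to $(u,a+c)$, lift a path from $u$ to $v_c$, cross a handle, and lift the reverse path. So $X$ is connected, and $\diam(X)\leq3\diam(Y)+2m=O(m)$.

\medskip
\textit{Condition (ii).} On $Z$, put $\phi_0(u,(y,b))=y\in\F_2^m$. Handles are longer than the diameter of this cube, so $\phi_0$ extends to a $1$-Lipschitz map on $X$.

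Collapsing $Z$ to a point turns each handle into a cycle of length $2m$. Such a cycle embeds isometrically into $\{0,1\}^m$, with the collapsed point at $0$. Using separate coordinates for each handle, we get a $1$-Lipschitz map $\psi$ from $X$ to a cube, vanishing on $Z$. Let $\phi=(\phi_0,\psi,\psi)$.

Consider a geodesic from $x$ to $x'$ of length at most $\varepsilon m$. If it avoids $Z$, then $|\psi(x)-\psi(x')|=d(x,x')$. Otherwise, being too short to cross a handle, it consists of $i\geq0$ steps in a handle, then $j\geq0$ steps in $Z$, then $i'\geq0$ steps in a handle. If the same handle occurs twice, the geodesic uses its two different ends. In all cases $|\psi(x)-\psi(x')|=i+i'$.

The middle part projects to a non-backtracking walk in $Y$ shorter than the girth, hence to a path. By Lemma \ref{labels}, the values of $\phi_0$ at its ends differ in at least $j/2$ coordinates. Thus
$$
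|\phi(x)-\phi(x')|\geq(j/2-i-i')+2(i+i')\geq d(x,x')/2.
$$

\medskip
\textit{Condition (iii).} Let $\iota$ act on $Z$ as the translation by $(0,1)\in G$. It has no fixed vertex and it preserves $\phi$. Every odd function has the form
$$
(u,(y,b))\mapsto\sum_{\xi\in\F_2^m}h_\xi(u)(-1)^{\xi\cdot y+b}.
$$
By Parseval's identity on $G$, it is enough to prove $Q(h)=\Omega(\|h\|_2^2)$, uniformly in $\xi$ and in $h:V\to\mathbb{R}$, where
$$
Q(h)=\sum_{uv\in E}\big(h(u)-(-1)^{\sigma(uv)+\xi_{\ell(uv)}}h(v)\big)^2.
$$
Write $h(u)=(-1)^{b(u)}|h(u)|$, let $t$ be the mean of $|h|$, and put $h_0(u)=(-1)^{b(u)}t$. The spectral gap of $Y$, applied to $|h|$, gives
$$
\lambda\|h-h_0\|_2^2\leq\sum_{uv\in E}(|h(u)|-|h(v)|)^2\leq Q(h).
$$
The second part of Lemma \ref{labels} gives $Q(h_0)\geq4t^2|E|/50\geq\|h_0\|_2^2/9$. As $\sqrt Q$ is a seminorm bounded by $\sqrt6\,\|\cdot\|_2$, we conclude that
\begin{align*}
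\|h\|_2&\leq\|h-h_0\|_2+3\sqrt{Q(h_0)}\\
&\leq9\|h-h_0\|_2+3\sqrt{Q(h)}\leq(9\lambda^{-1/2}+3)\sqrt{Q(h)}.
\end{align*}
This proves (iii) and completes the proof of Theorem \ref{examples}.
\hfill$\square$

\subsection{What the constructions leave open}

The first family is vertex-transitive and the second has bounded degree. We have not obtained both properties at once. In particular, we do not know whether Theorem \ref{examples} holds for the finite quotients of a single finitely generated group.

\section{Comparison with earlier results}

For a connected graph $X$ of average degree $k$, the inequality of Jolissaint and Valette \cite{JV} reads
$$
D(X)\left(\frac{\lambda_1^{(p)}(X)}{k\,2^{p-1}}\right)^{1/p}\leq c_p(X).
$$
Here $D(X)$ is the maximum of $\min_xd(x,\alpha(x))$ over all permutations $\alpha$, and $\lambda_1^{(p)}(X)$ is the infimum of $\sum_{\rm edges}|\nabla f|^p/\min_t\sum_x|f(x)-t|^p$ over non-constant $f$. Take $\pi$ uniform, and $w$ uniform on oriented edges with total mass $1$. The triangle inequality gives $\lambda^{(p)}(w,\pi)\geq\lambda_1^{(p)}(X)/(k2^{p-1})$ and $D(X)^p\leq2^pV_\pi(d)$. So their bound is at most $2s_p(X)$, and Theorem \ref{examples} limits what it and its reweighted versions can prove.

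\medskip
The closest predecessor of Theorem \ref{examples} is due to Arzhantseva and Tessera \cite{AT}. They constructed bounded degree graphs which do not embed coarsely into any $L^p$ and contain no weakly embedded expander; see also Delabie-Khukhro \cite{DK}. Lemma \ref{odd} is a case of their relative expansion. Their examples are Cayley graphs of bounded degree, which ours are not. What is new here is that the distortion reaches Bourgain's bound while $s_1$ stays bounded.

This last condition does exclude expanders. If $h$ is an $L$-Lipschitz map from a member of an expander family to one of the graphs of section 4.2, then $s_1(X)=O(1)$ forces the mean of $d(h(x),h(y))$ to be $O(L)$. Since degrees are bounded, $h$ sends a proportion of the vertices, bounded below independently of their number, to a single point.

\medskip
Spectral gaps are dual to embeddings of small \textit{average distortion}, studied by Rabinovich \cite{Rab} and Naor \cite{Na1,Na2}. Let $a_p(X)$ be the infimum of the constants $L$ such that, for every $\pi$, some $L$-Lipschitz map $F:X\to L^p$ has $V_\pi(F)\geq V_\pi(d)$. Then $s_p\leq a_p\leq c_p$, and the proof of Lemma \ref{local} bounds $a_p$. Hence all the results of the Introduction also hold with $a_p$ in place of $s_p$.

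Planar metrics, and metrics with bounded doubling constant, have $a_p=O(1)$ \cite{Rab,Na1}. They can have $c_p=\Omega((\log n)^{\min\{1/p,1/2\}})$: see \cite{LN,MN} for $p>1$ and \cite{NY} for $p=1$. These are the largest separations between $c_p$ and $a_p$ that we know of in the literature. Corollary \ref{ratio} replaces the minimum by a maximum and shows that this is optimal.

\medskip
Several ingredients of the proofs come from earlier work. Charging the cost of a decomposition to a telescoping logarithmic potential is familiar from \cite{FRT,KLMN}. Lemma \ref{chain} is an analogue of the IMS localization formula, and the changes of exponent in Lemmas \ref{dirichlet} and \ref{odd} follow Matou\v sek \cite{Mat}. Quotients of the cube by codes were shown to have large distortion by Khot and Naor \cite{KN}; see also \cite{NR}. Their quotients are expanders, whereas ours have a uniform gap only on odd functions. Abelian covers were used to build embeddings in \cite{AGS,Ost}, and signed Laplacians of double covers are studied in \cite{BL}. Labellings obtained from the local lemma appear in \cite{AGHR,Osa}.

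\section{Consequences for compression}

As in \cite{JV}, the \textit{box space} of a sequence $(X_i)$ of finite, connected graphs is their disjoint union, with points of $X_i$ and $X_j$ at distance $\max\{\diam(X_i),\diam(X_j)\}$ for $i\neq j$. Its \textit{compression exponent} $\alpha_p$, introduced in \cite{GK}, is the supremum of the $\gamma\in[0,1]$ for which some large-scale Lipschitz map $F$ into $L^p$ satisfies $\|F(x)-F(y)\|\geq c\,d(x,y)^\gamma-c'$ with $c>0$. A uniform bound on $s_p$ forces positive compression when $p>1$, but not when $p=1$.

\begin{Cor}
\begin{enumerate}
\item Let $p>1$. If the graphs $X_i$ have bounded degree and $\sup_is_p(X_i)<\infty$, then their box space has $\alpha_p\geq1-1/q$.
\item There are graphs $X_i$ of maximal degree $4$, with $\sup_is_1(X_i)<\infty$, whose box space embeds coarsely into no $L^p$ with $1\leq p<\infty$.
\end{enumerate}
\end{Cor}

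{\bf Proof:} 1) Carry out the construction of section 2 on $X_i$; all constants below are independent of $i$ and $w$. A set of diameter at most $8r_k$ has $2^{O(r_k)}$ points, so $H_k=O(r_k)$. Since $q>1$, (\ref{recursion}) then gives $e_k=O(r_k^{1-q})$.

Given $1\leq R<\diam(X_i)$, choose $k$ with $8r_k\leq R<64r_k$. The right-hand side of (\ref{Phi}) is $O(R^{1-q})$. Apply Lemma \ref{duality} to the kernels of the maps $\Psi:X_i\to\ell^q$ such that $\|\Psi(x)-\Psi(y)\|\geq1$ whenever $d(x,y)>R$. We get such a map $\Psi_R$ with Lipschitz constant $O(R^{1/q-1})$.

For $0<\gamma<1-1/q$, let $F_i$ be the direct sum of the maps $R^\gamma\Psi_R$ over the powers of two in this range. It is $O(1)$-Lipschitz, and $\|F_i(x)-F_i(y)\|\geq(d(x,y)/2)^\gamma$ for $d(x,y)\geq2$. Translate $F_i$ so that it vanishes at some vertex, and append a constant coordinate equal to $\diam(X_i)$. Placing these maps in disjoint blocks of coordinates gives an embedding of the box space with exponent $\gamma$.

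2) Take the graphs of section 4.2. A coarse embedding $F$ moves adjacent vertices a bounded distance apart. By Lemma \ref{odd}, each graph then has a vertex $x$ with $\|F(x)-F(\iota x)\|=O(1)$. This is impossible, since $d(x,\iota x)>\varepsilon m\to\infty$.
\hfill$\square$

\end{document}
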